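# Secant varieties to osculating varieties and a Nagata theorem for projective manifolds

Claude

*Autonomous unpublished manuscript*

**ABSTRACT:** Let $X\subset\mathbb P^N$ be a smooth complex variety of dimension $n\ge 2$ and degree $v$, other than a linear space, a quadric, a Veronese surface or a scroll over a curve. We prove that the analogue of Nagata's inequality holds at $s$ very general points of $X$ as soon as $s\ge v(1+1/v)^n$. For $v\ge n$ this threshold is less than $v+2n$, while the previous one was $2^nv$. In particular we obtain Iarrobino's inequality in $\mathbb P^n$, $n\ge3$, for all $s\ge 2^n+n+1$. For such $s$, the $s$-secant variety to the $k$-th osculating variety of the $d$-uple embedding of $X$ has the expected dimension, except possibly for $k$ in an explicit interval whose length does not depend on $d$.

## Introduction.

The model for all results on the postulation of fat points is the following (see [AH1]).

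**Theorem 0.1.** *(Alexander–Hirschowitz) A general union of $s$ double points of $\mathbb P^n$ has maximal rank in degree $d\ge3$, unless $(n,d,s)$ is $(2,4,5)$, $(3,4,9)$, $(4,3,7)$ or $(4,4,14)$.*

By Terracini's Lemma this computes the dimensions of the secant varieties of the Veronese variety $V_{n,d}$. Bernardi, Catalisano, Gimigliano and Idà ([BCGI1], [BCGI2]) posed the same problem for the $k$-th osculating variety $O_{k,n,d}$ of $V_{n,d}$.

**Question Q(k,n,d):** *For which $s$ is $\sigma_s(O_{k,n,d})$ defective?*

The case $k=1$ was reduced to cubics in [BCGI2] and completed in [AV]. For any $k$, the variety $\sigma_s(O_{k,n,d})$ is not defective if $s$ general points of multiplicity $k+2$ impose independent conditions in degree $d$. The same holds if no form of degree $d$ has multiplicity $k+1$ at $s$ general points.

By [AH2] this settles the question when $d$ is large with respect to $k$. When $k$ grows with $d$, one meets the following problem. It is due to Nagata [N] for $\mathbb P^2$, to Iarrobino [I] for $\mathbb P^n$, and to Szemberg [Sz] in general.

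**Problem.** *Let $L$ be an ample line bundle on an $n$-fold $X$. For which $s$ does every divisor of $|dL|$ with multiplicity at least $m$ at $s$ very general points satisfy $m\le d\,(L^n/s)^{1/n}$?*

A count of conditions shows that no smaller constant is possible. In $\mathbb P^n$ the inequality is expected for $s\ge 2^n$, with a few exceptions for $n\le3$, and Évain [Ev] proved it when $s$ is an $n$-th power. OpenAI recently proved Nagata's conjecture [O1], and the inequality on every $X$ for $s\gg0$ [O2]. Ito ([It], Theorem 1.1; see also [LU]) obtained from that proof the following threshold.

**Theorem 0.2.** *If $L$ is very ample, the inequality holds for $s\ge 2^nL^n$ when $X\not\cong\mathbb P^n$, and for $s\ge3^n$ when $X=\mathbb P^n$.*

Our main result (Theorems 3.1 and 3.2) removes the factor $2^n$.

**Theorem 0.3.** *Let $X$ be a smooth complex projective variety of dimension $n\ge2$, let $L$ be very ample, and put $v=L^n$. Assume that $(X,L)$ is not $(\mathbb P^n,\mathcal O(1))$, $(\mathbb P^2,\mathcal O(2))$, a quadric, or a scroll over a curve. Let*
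$$s\ge v\left(1+\frac1v\right)^n,\qquad w=\left(\frac vs\right)^{1/n},$$
*and let $P_1,\dots,P_s\in X$ be very general. Then:*

*(i) if a nonzero section of $dL$ vanishes to order at least $m$ at every $P_i$, then $m\le wd$;*

*(ii) the class $L-w(E_1+\dots+E_s)$ is nef on the blow-up of $X$ at the $P_i$'s. In other words, the $s$-point Seshadri constant of $L$ is maximal.*

For $v\ge n$ it is enough that $s\ge v+2n$. For $n\ge 3$ the coefficient $1$ of $v$ is optimal, and some term depending on $n$ is necessary (Remark 3.3). For Question Q(k,n,d) we get that, if $n\ge3$ and $s\ge2^n+n+1$, then $\sigma_s(O_{k,n,d})$ can be defective only when
$$\left(\frac{d+n+1}{k+n+1}\right)^n\le s\le\left(\frac d{k+1}\right)^n .$$

The general scheme of the proof is that of [O1], [O2]. One degenerates the linear system to a simplex of monomials and reshapes the simplex until it matches the $s$ points. This requires $n-1$ real parameters. In [O2] each parameter comes from a new nodal curve, and each such curve costs a factor $2$ in one direction.

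Here all the parameters come from one curve. We find it inside a degenerate singular point of a curve section of $X$. Before letting it acquire a node, we make $n-2$ changes of coordinates with moving poles, each costing at most a factor $1+1/v$.

Three steps are adapted from earlier work. The monomial case of Lemma 1.6 is a form of the "compression" of [O2], [It]. Lemma 1.5 corresponds to the last step of those proofs. Lemma 2.3 is a version with several marked points of the slope estimate of Bruce [B].

We do not answer Question Q(k,n,d) completely. The interval above is left undecided, and so are the values $s\le2^n+n$. Unequal multiplicities are not treated.

## Section 1: Preliminaries and Notations.

We work over $\mathbb C$, and the number $s$ of points is fixed.

**1.1 Notations.**

(i) If $D$ is a divisor with real coefficients on a smooth projective curve $\Gamma$, then $D_q$ is its coefficient at $q$. We write $H^0(D)$ for the space of rational functions $\varphi$ with $\operatorname{div}\varphi+D\ge0$, together with $0$.

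(ii) We put $z=(z_1,\dots,z_{n-1})$. For $j\in\mathbb N^{n-1}$ we put $z^j=\prod z_l^{j_l}$ and $|j|=\sum j_l$.

(iii) We call $(X,L)$ *admissible* if it satisfies the hypotheses of Theorem 0.3. By a theorem of Sommese and Van de Ven [SV], the bundle $K_X+(n-1)L$ is then globally generated.

**Definition 1.2.** Let $W$ be a finite dimensional space of meromorphic functions on a connected complex manifold $U$. Consider $s$ distinct points $P_i$ where these functions are holomorphic, and the map
$$W\longrightarrow\bigoplus_{i=1}^s\mathcal O_{P_i}/\mathfrak m_{P_i}^m .$$
We denote by $\tau(W)$ the largest $m$ such that this map has a nonzero kernel for every choice of the points.

Injectivity is the non-vanishing of some minor. So if it holds for one choice of the points, it holds on a dense open set of choices. Hence $\tau(W)$ does not change if we shrink $U$, change coordinates, or multiply $W$ by a nonzero meromorphic function. In particular $\tau(H^0(X,dL))$ is defined. Clearly $W\subset W'$ implies $\tau(W)\le\tau(W')$.

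**Lemma 1.3.** *Let $\Delta$ be a disc with coordinate $t$, and let $F_1,\dots,F_\rho$ be holomorphic on $U\times\Delta$. Let $W_t$ be the span of their restrictions to $U\times\{t\}$.*

*(a) If the restrictions at $t=0$ are independent, then $\tau(W_t)\le\tau(W_0)$ for small $t$. If the family is algebraic over an irreducible curve, this holds for all but finitely many $t$.*

*(b) If the restrictions are independent for some $t$, then a change of basis in $GL_\rho(\mathbb C[t,t^{-1}])$ gives holomorphic functions whose restrictions at $t=0$ are independent.*

*Proof:* Part (a) holds because injectivity is an open condition.

For (b), choose points $u_1,\dots,u_\rho$ such that $\det(F_i(u_h,t))$ is not identically zero. If a nontrivial combination $\sum c_iF_i$ vanishes at $t=0$, replace one of the $F_i$'s occurring in it by $t^{-1}\sum c_iF_i$. The order of the determinant at $t=0$ drops by one, so the process stops. ∎

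We call the space $W_0$ obtained from (b) the *limit* of the family. For example, rescale some of the coordinates by $t$. The limit of a fixed space $W$ is then spanned by the lowest order parts, in those coordinates, of the elements of $W$. So passing to lowest order parts cannot decrease $\tau$.

**Definition 1.4.** A *cone* over a smooth projective curve $\Gamma$ is a sequence $(A;N_1,\dots,N_{n-1})$ of real divisors of positive degree. It defines a finite dimensional space of functions on $\Gamma\times\mathbb C^{n-1}$:
$$W(A;N)=\bigoplus_{j\in\mathbb N^{n-1}}H^0\Big(A-\sum_l j_lN_l\Big)\,z^j .$$
Its *widths* are the numbers $a_l=\deg A/\deg N_l$, and its *volume* is $\deg A\cdot a_1\cdots a_{n-1}$.

**Lemma 1.5.** *One has $\tau(W(A;N))\le\max\{a_1,\dots,a_{n-1},\ \deg A/s\}$.*

*Proof:* Put $a=\max a_l$. Take the $s$ points on $\Gamma\times\{0\}$, away from the supports of the divisors. Suppose that $\sum\varphi_jz^j$ vanishes to order $m$ at them, and choose $j$ with $\varphi_j\ne0$. Counting the zeros of $\varphi_j$ gives
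$$\max\{0,\ s(m-|j|)\}\le\deg\Big(A-\sum j_lN_l\Big)\le\Big(1-\frac{|j|}a\Big)\deg A .$$
So $|j|\le a$, and $m\le\frac{|j|}a\,a+\big(1-\frac{|j|}a\big)\frac{\deg A}s$. ∎

The next lemma decreases one width without changing the volume.

**Lemma 1.6.** *Let $(A;N)$ be a cone over $\Gamma$. Fix an index $l$, a point $p\in\Gamma$ and a real number $\delta\ge0$. Assume that there is a rational function $g\neq0$ such that*
$$\operatorname{div}g+N_l+\delta p\quad\text{is effective and has coefficient }0\text{ at }p .$$
*Put $\lambda=1+\delta/\deg N_l$ and*
$$A'=A+(\lambda-1)(\deg A)\,p,\qquad N_l'=N_l+(\lambda^2-1)(\deg N_l)\,p,$$
$$N_h'=N_h+(\lambda-1)(\deg N_h)\,p\quad(h\ne l).$$
*Then $\tau(W(A;N))\le\tau(W(A';N'))$. The new cone has $l$-th width $a_l/\lambda$. Its other widths and its volume are unchanged.*

*Proof:* The degree of $N_l$ is multiplied by $\lambda^2$ and all the other degrees by $\lambda$. This gives the assertions on widths and volume.

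Take $z_l-g$ as a new coordinate in place of $z_l$. By Lemma 1.3, it is enough to show that the lowest order parts in this coordinate belong to $W(A';N')$. We may fix the exponents $j_h$ for $h\ne l$. Put
$$B=A-\sum_{h\ne l}j_hN_h,\qquad D=N_l,\qquad \nu=\deg D .$$
We must study the polynomials $F=\sum_i\varphi_iz_l^i\neq0$ with $\varphi_i\in H^0(B-iD)$.

For $q\in\Gamma$, define on $\mathbb C(\Gamma)[z_l]$
$$\omega_q\Big(\sum\psi_iz_l^i\Big)=\min_i\,(\operatorname{ord}_q\psi_i-iD_q).$$
By Gauss' Lemma, $\omega_q$ is additive on products. The condition on $F$ says that $\omega_q(F)\ge-B_q$ for all $q$. The hypothesis on $g$ says that
$$\omega_q(z_l-g)=-D_q\quad(q\ne p),\qquad \omega_p(z_l-g)=-D_p-\delta .$$

Write $F=(z_l-g)^c\,G$, where $G=\sum\psi_iz_l^i$ and $G(g)\ne0$. The lowest order part of $F$ is $G(g)(z_l-g)^c$. Additivity gives
$$\psi_i\in H^0\big(B-(c+i)D-c\delta p\big).$$
If $\psi_i\ne0$, this divisor has non-negative degree, so $i\le\deg B/\nu-c\lambda$. Since $g\in H^0(D+\delta p)$, we also have $\psi_ig^i\in H^0(B-cD+(i-c)\delta p)$. Now
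$$(i-c)\delta\le\frac\delta\nu\deg B-c(\lambda+1)\delta=(\lambda-1)\deg B-c(\lambda^2-1)\nu .$$
Therefore $G(g)\in H^0\big(A'-\sum_{h\ne l}j_hN'_h-cN_l'\big)$, as required. ∎

## 2. Two degenerations of curves.

The function $g$ of Lemma 1.6 need not exist on a curve section of $X$, because $L$ is usually special there. So we first replace the curve section by a hyperelliptic curve.

In this section $(X,L)$ is admissible. We fix a smooth surface $S\subset X$ cut out by $n-2$ general members of $|L|$, and we denote by $\mathcal V$ the image of $H^0(X,L)$ in $H^0(S,L)$.

**Lemma 2.1.** *There are an integer $e\ge3$, a point $P\in S$ with local analytic coordinates $\xi,\eta$, and sections $f,\ell_0,\ell_1,\ell_2\in\mathcal V$ such that $\ell_0(P)\ne0$ and*
$$f/\ell_0=\eta^2-\xi^e,\qquad \ell_1/\ell_0\equiv\xi,\quad \ell_2/\ell_0\equiv\eta\pmod{\mathfrak m_P^2},\qquad \ell_2/\ell_0\in(\eta,\xi^{e-1}).$$

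*Proof:* By 1.1 (iii) and adjunction, $K_S+L$ is globally generated. So $h^0(K_S+L)>0$. Moreover $S$ contains only finitely many lines, since $K_S+L$ would have negative degree on a moving line.

Let $\Sigma\subset\mathbb P(\mathcal V)$ be the closed set of the curves having a singular point which is not an ordinary node. By Appendix A.1, every plane of $\mathbb P(\mathcal V)$ meets $\Sigma$. Hence $\Sigma$ has a component $\Sigma_0$ of codimension at most $2$. Let $f$ be general in $\Sigma_0$. The affine tangent space $T\subset\mathcal V$ to $\Sigma_0$ at $f$ has codimension at most $2$.

Consider the set of pairs $(f',P')$, where $f'\in\Sigma_0$ and $P'$ is a non-nodal singular point of $f'$. Let $I$ be a component dominating $\Sigma_0$, and let $(f,P)$ be general in $I$. By generic smoothness, every element of $T$ is the derivative $\dot f$ of an arc $(f_t,P_t)$ in $I$ through $(f,P)$. Differentiating $f_t(P_t)=0$ gives $\dot f(P)=0$.

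Suppose that $f$ is not reduced. Then we can choose $I$ with one-dimensional fibres over $\Sigma_0$, so $T$ vanishes along a multiple component $R$ of $f$. Since $T$ has codimension at most $2$, the curve $R$ is a line. There are finitely many lines, so all members of $\Sigma_0$ are singular along one fixed line. But being singular at one fixed point is already three conditions, a contradiction. Hence $f$ is reduced.

Suppose that $f$ has multiplicity at least $3$ at $P$. Then the same holds along $I$, and differentiation gives $T\subset\mathfrak m_P^2$. This is again three conditions, a contradiction.

So $P$ is an isolated double point which is not a node. Choose $\ell_0$ with $\ell_0(P)\neq0$. Then $f/\ell_0=\eta^2-\xi^e$ in suitable coordinates, with $e\ge3$. The integer $e$ is constant on $I$ near its general point $(f,P)$. By the splitting lemma with parameters, along any arc in $I$ we can write $f_t/\ell_0=\eta_t^2-\xi_t^e$, with coordinates holomorphic in $t$. Differentiating, we get $\dot f/\ell_0\in(\eta,\xi^{e-1})$.

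Thus the image of $\mathcal V/\ell_0$ in $\mathcal O_P/(\eta,\xi^{e-1})$ has dimension at most $2$. By very ampleness there are $\ell_1,\ell_2$ with the stated linear parts, and the image is spanned by $1$ and $\ell_1/\ell_0$. So $(\ell_2-\alpha\ell_0-\beta\ell_1)/\ell_0\in(\eta,\xi^{e-1})$ for some constants $\alpha,\beta$. Comparing the terms of order at most one gives $\alpha=\beta=0$. ∎

With this $e$, let $\Gamma_b$ be the double cover of $\mathbb P^1$ whose affine part $\Gamma_b^\circ$ is
$$y^2=x^e-ex+e-1+b .$$
It is smooth for all but finitely many $b$. It has one point at infinity if $e$ is odd, and two if $e$ is even. For $b=0$ the right hand side has the double root $1$ and $e-2\ge1$ simple roots. So $\Gamma_0$ is irreducible with exactly one node.

**Proposition 2.2.** *Let $\Gamma_b$ be smooth. There is a real divisor $H$ of degree $v$ on $\Gamma_b$, supported at infinity and at least equal to the polar divisor of $y$, such that for all $d\ge1$*
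$$\tau(H^0(X,dL))\le\tau\big(W(dH;H,\dots,H)\big).$$

*Proof:* Let $\mathcal C\subset S\times\mathbb A^1$ be the family of curves $C_t$ defined by
$$f_t=f+e\,t^{2e-2}\ell_1-(e-1+b)\,t^{2e}\ell_0+t^{2e+1}f',$$
with $f'\in\mathcal V$ general. For general $t$, the curve $C_t$ is smooth and irreducible, and it is the transversal intersection of $n-1$ members of $|L|$ on $X$.

Divide the equations of these members by $\ell_0$, and use them as local coordinates $z_1,\dots,z_{n-1}$ normal to $C_t$. Since $\mathcal I_{C_t}^i/\mathcal I_{C_t}^{i+1}=\bigoplus_{|j|=i}\mathcal O_{C_t}(-iL)$, passing to lowest order parts in $z$ gives
$$\tau(H^0(X,dL))\le\tau\Big(\bigoplus_{|j|\le d}\ell_0^{\,|j|-d}\,H^0\big(C_t,(d-|j|)L\big)\,z^j\Big).\tag1$$

Now substitute $\xi=t^2x$ and $\eta=t^ey$. The equation of $\mathcal C$, divided by $t^{2e}\ell_0$, becomes
$$y^2-(x^e-ex+e-1+b)+t\,(\cdots)=0.\tag2$$
This defines an analytic surface which is smooth over the $t$-line along its fibre $\Gamma_b^\circ$ at $t=0$.

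Let $\sigma$ be a section of $iL$ on $\mathcal C$ which is not zero on the general fibre. On the surface (2), the function $\sigma/\ell_0^i$ is a power of $t$ times a function with nonzero restriction to $\Gamma_b^\circ$. Let $R_i$ be the vector space formed by these restrictions and $0$. It is the limit of the spaces $\ell_0^{-i}H^0(C_t,iL)$, and it has the following properties.

(a) *The elements of $R_i$ are polynomials in $x,y$.* Indeed, $\sigma/\ell_0^i$ is the restriction of a power series in $\xi,\eta,t$. After the substitution it is a power series in $t$ with coefficients in $\mathbb C[x,y]$, and so is the left hand side of (2). If its first coefficient vanishes on $\Gamma_b^\circ$, we remove it by subtracting a multiple of (2). After finitely many steps we reach a first coefficient which does not vanish on $\Gamma_b^\circ$.

(b) *A nonzero element of $R_i$ has at most $iv$ zeros on $\Gamma_b^\circ$, counted with multiplicity.* By Hurwitz' theorem they persist as zeros of $\sigma$ on $C_t$, where $iL$ has degree $iv$.

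(c) *One has $R_iR_{i'}\subset R_{i+i'}$ and $1,y\in R_1$.* The element $y$ comes from $\ell_2$, by Lemma 2.1 and because $2(e-1)>e$.

For a point $q$ at infinity, let $\alpha_q(i)\ge0$ be the largest order of pole at $q$ of an element of $R_i$. A general element attains all these maxima, so (a) and (b) give $\sum_q\alpha_q(i)\le iv$. By (c), each $\alpha_q$ is superadditive. Hence
$$\theta_q=\sup_i\frac{\alpha_q(i)}i=\lim_i\frac{\alpha_q(i)}i$$
exists, and $\sum_q\theta_q\le v$.

Let $H$ be $\sum\theta_q\,q$, with one coefficient increased, if necessary, to make its degree $v$. Then $R_i\subset H^0(iH)$ for all $i$, and in particular $y\in H^0(H)$. We conclude by (1) and Lemma 1.3. ∎

Next we let $b$ tend to $0$. Fix $M\ge3$, put $b=t^M$, and resolve minimally the resulting $A_{M-1}$ singularity of the total space. We obtain a smooth surface whose special fibre is a reduced cycle of $M$ curves. One of them is the normalization of $\Gamma_0$, and the others are rational. Number them cyclically $Z_0,\dots,Z_{M-1}$, in any way such that $Z_0$ is not the normalization of $\Gamma_0$. Identify $Z_0$ with $\mathbb P^1$ so that $Z_0\cap Z_1=0$ and $Z_0\cap Z_{M-1}=\infty$.

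After an étale base change, we can choose sections through finitely many prescribed smooth points of the special fibre. A section meeting $Z_i$, with $1\le i\le M-1$, is said to have *position* $i/M$. Let $D=\sum D_qq$ be a real combination of such sections, with positions $\sigma_q$. We put
$$u(D)=\sum D_q\sigma_q,\qquad \overline D=\big(\deg D-u(D)\big)\,[0]+u(D)\,[\infty].$$

**Lemma 2.3.** *Let $(A;N)$ be a cone whose divisors are real combinations of such sections. Then, for all but finitely many fibres,*
$$\tau(W(A_t;N_t))\le\tau(W(\overline A;\overline N)).$$

*Proof:* The map $D\mapsto\overline D$ is linear. So by Lemma 1.3 it is enough to show that the limit of $H^0(D_t)$ on $Z_0$ lies in $H^0(\overline D)$.

An element of the limit is the restriction to $Z_0$ of a rational function $\varphi$ such that, near the special fibre,
$$\operatorname{div}\varphi=\sum_ic_iZ_i+G,\qquad c_0=0,$$
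where $G$ is horizontal and $G+D\ge0$. Put $c_M=c_0$. Intersecting with $Z_i$ gives
$$c_{i-1}-2c_i+c_{i+1}+G\cdot Z_i=0\qquad(1\le i\le M-1).$$
Multiply these equations by $i/M$, respectively by $1-i/M$, and add them. We get
$$c_{M-1}=\sum_{i=1}^{M-1}\frac iM\,G\cdot Z_i\ge-u(D),\qquad c_1=\sum_{i=1}^{M-1}\Big(1-\frac iM\Big)G\cdot Z_i\ge u(D)-\deg D .$$
The support of $D$ does not meet $Z_0$, so $G$ is effective near $Z_0$. Hence
$$\operatorname{div}(\varphi|_{Z_0})\ge c_1[0]+c_{M-1}[\infty]\ge-\overline D .\qquad∎$$

## 3. On Nagata's problem.

In this section $(X,L)$ is admissible, $s\ge v(1+1/v)^n$ and $w=(v/s)^{1/n}$. The condition on $s$ is equivalent to
$$w\le\frac v{v+1}.$$

**Theorem 3.1.** *For every $d\ge1$ one has $\tau(H^0(X,dL))\le wd$.*

For each pair $(d,m)$ with $m>wd$, this gives a non-empty Zariski open subset of $X^s$ on which no nonzero section of $dL$ vanishes to order $m$ at all the points. Intersecting these countably many sets gives part (i) of Theorem 0.3.

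*Proof:* Fix $d$ and a real number $w'$ with $0<w'<w$. There are five steps.

*Step 1. Passing to the curves $\Gamma_b$.* The divisor $H$ of Proposition 2.2 may depend on $b$. However, $W(dH;H,\dots,H)$ depends only on the divisors $\lfloor iH\rfloor$ with $i\le d$, and there are finitely many possibilities for them. So we can fix the coefficients of $H$ in such a way that the inequality of Proposition 2.2 holds, for our $d$, for all $b$ in an infinite set $\mathcal B$. The cone $(dH;H,\dots,H)$ has all its widths equal to $d$, and volume $vd^n$.

*Step 2. Adding moving poles.* This step is empty if $n=2$. Let $b\in\mathcal B$, and let $p_2,\dots,p_{n-1}$ be any distinct points of $\Gamma_b^\circ$ with $y(p_l)\ne0$. The function
$$g_l=\frac{y+y(p_l)}{x-x(p_l)}$$
has a simple pole at $p_l$ and no other pole on $\Gamma_b^\circ$. Its poles at infinity are bounded by those of $y$, hence by $H$.

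Apply Lemma 1.6 for $l=2,\dots,n-1$ in turn, with $p=p_l$, $\delta=1$ and $g=g_l$. Just before index $l$ is treated, one has
$$\tfrac1dA=N_1=N_l=\dots=N_{n-1}=H+p_2+\dots+p_{l-1}.$$
So the hypothesis of the lemma holds, with factor
$$\lambda_l=1+\frac1{v+l-2}\le\frac{v+1}v .$$
At the end we have a cone with
$$\tfrac1dA=N_1=H+\sum_{h\ge2}p_h,\qquad N_l=N_1+\lambda_lp_l+(\lambda_l-1)\sum_{h>l}p_h\quad(l\ge2).\tag3$$
It satisfies $\tau(H^0(X,dL))\le\tau(W(A;N))$. Its volume is $vd^n$. Its widths are $a_1=d$ and $a_l=d/\lambda_l$ for $l\ge2$, so all of them are at least $dw$.

*Step 3. Choosing the positions.* Put $\nu_l=\deg N_l$ and
$$\Lambda_l^*=\prod_{h\le l}\frac{a_h}{dw'}\qquad(1\le l\le n-1).$$
Since $w'<w$, we have $1<\Lambda_1^*<\dots<\Lambda_{n-1}^*$.

Give a position $\sigma_1\in(0,1)$ to the points at infinity, and a position $\sigma_l\in(0,1)$ to $p_l$. By (3),
$$u(N_1)=v\sigma_1+\sum_{h\ge2}\sigma_h,\qquad u(N_l)-u(N_1)=\lambda_l\sigma_l+(\lambda_l-1)\sum_{h>l}\sigma_h\quad(l\ge2).$$
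Since $\lambda_l>1$, we can choose $\sigma_{n-1},\dots,\sigma_2$, in this order, so that the differences $u(N_l)-u(N_1)$ take any prescribed values modulo $\mathbb Z$. Since $v>1$, we can then choose $\sigma_1$ so that $u(N_1)$ takes any prescribed value modulo $\mathbb Z$. Hence there are real positions such that $u(N_l)+(\Lambda_l^*-1)\nu_l\in\mathbb Z$ for all $l$.

Replace these positions by nearby rational numbers with a common denominator $M\ge3$. Then there are numbers $1=\Lambda_0<\Lambda_1<\dots<\Lambda_{n-1}$, with $\Lambda_l$ as close as we wish to $\Lambda_l^*$, such that
$$\gamma_l:=u(N_l)+(\Lambda_l-1)\nu_l\in\mathbb Z\qquad(1\le l\le n-1).\tag4$$

*Step 4. Passing to $\mathbb P^1$.* In the family of Lemma 2.3, number the cycle so that the normalization of $\Gamma_0$ is $Z_{M\sigma_1}$. The sections at infinity then have position $\sigma_1$. Let $p_l$ be a section through a general point of $Z_{M\sigma_l}$.

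On all but finitely many fibres, the points $p_l$ satisfy the conditions of Step 2 and the conclusion of Lemma 2.3 holds. Since $\mathcal B$ is infinite, one of these fibres has $b\in\mathcal B$. Therefore
$$\tau(H^0(X,dL))\le\tau(W(\overline A;\overline N)).$$
Degrees, widths and volume have not changed.

*Step 5. Equalizing the widths.* Let $\zeta$ be the coordinate on $\mathbb P^1$. Apply Lemma 1.6 for $l=1,\dots,n-1$ in turn, with
$$p=\infty,\qquad g=\zeta^{\gamma_l},\qquad\delta=(\Lambda_l-\Lambda_{l-1})\nu_l .$$
Just before index $l$ is treated, the $l$-th divisor is $\overline N_l+(\Lambda_{l-1}-1)\nu_l[\infty]$, of degree $\Lambda_{l-1}\nu_l$. Add $\operatorname{div}g+\delta[\infty]$ to it. By (4), the result has coefficient $0$ at $\infty$. It is supported at $0$ and has positive degree, so it is effective. Thus the lemma applies, with factor $\Lambda_l/\Lambda_{l-1}$.

The final cone has volume $vd^n$ and widths $a_l\Lambda_{l-1}/\Lambda_l$. These widths are as close as we wish to $dw'$. So the degree of its first divisor is as close as we wish to $dv/w'^{\,n-1}$. By Lemma 1.5,
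$$\tau(H^0(X,dL))\le d\,\max\Big\{w',\ \frac v{s\,w'^{\,n-1}}\Big\}.$$
Let $w'$ tend to $w$. Since $v=sw^n$, both terms tend to $w$. ∎

Let $\widetilde X$ be the blow-up of $X$ at $s$ very general points, and put $E=E_1+\dots+E_s$. We write $L$ also for its pull-back.

**Theorem 3.2.** *The class $L-wE$ is nef.*

*Proof:* We use two facts from [ELMNP], Theorems A and B. For a curve $C$, the asymptotic order of vanishing $\operatorname{ord}_C\|D\|$ is continuous on the big cone. It is positive exactly when $C$ lies in the restricted base locus of $D$, and so in particular when $D\cdot C<0$.

Suppose that $(L-wE)\cdot C<0$ for an irreducible curve $C$. Then $E\cdot C>0$, so $C$ contains a point $Q$ of, say, $E_1$. Choose $0<u_1<u_2<w$ such that $(L-uE)\cdot C<0$ for all $u\in[u_1,u_2]$. These classes are big, by a count of conditions.

Hence there is a constant $c$, with $0<c<u_1$, having the following property. Whenever $u_1d\le m\le u_2d$, every section of $dL-mE$ vanishes to order at least $cd$ along $C$, and therefore at $Q$.

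Restriction to $E$ gives an injection
$$H^0(dL-mE)/H^0(dL-(m+1)E)\hookrightarrow\bigoplus_{i=1}^sH^0(E_i,\mathcal O(m)).$$
For $u_1d\le m\le u_2d$, the image consists of forms vanishing to order at least $cd$ at $Q$. So it has codimension at least $(cd)^{n-1}/(n-1)!$. By Theorem 3.1, $H^0(dL-mE)=0$ for $m>wd$. Adding over $0\le m\le wd$, we get
$$h^0(dL)\le\frac{sw^n}{n!}\,d^n-\frac{(u_2-u_1)c^{n-1}}{(n-1)!}\,d^n+O(d^{n-1}).$$
This contradicts $h^0(dL)=vd^n/n!+O(d^{n-1})$, because $sw^n=v$. ∎

This completes the proof of Theorem 0.3. Nefness gives the corresponding inequality for cycles of every dimension: an irreducible subvariety $Y\subset X$ of dimension $r\ge1$ satisfies $\deg Y\ge w^r\sum_i\operatorname{mult}_{P_i}Y$.

**Remark 3.3.** (a) If $X$ is covered by lines, nefness forces $w\le1$, that is, $s\ge v$. For $n\ge3$ there are admissible examples of arbitrarily large degree, such as Segre products of a line with a hypersurface of large degree. So the coefficient of $v$ in the threshold cannot be lowered.

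(b) The condition $s\ge v$ is not sufficient. If $X$ spans $\mathbb P^N$ and $v<s\le N$, a hyperplane through the $s$ points violates part (i). This happens for $V_{3,2}$ with $s=9$. It also happens for hypersurfaces of degree $3\le v\le n$ with $s=n+1$. So no threshold $v+C$, with $C$ independent of $n$, is possible.

(c) For $n=2$ only Step 3 imposes a condition, namely $w\le1$, so the proof works for $s\ge v$. For surfaces having an integral curve with a node in $|L|$, this is already in [B] and [It]. The new cases are those with $n\ge3$.

## 4. On Question Q(k,n,d).

Let $O_{k,X,d}$ be the $k$-th osculating variety of $X$ embedded by $|dL|$. Let $\sigma_s(O_{k,X,d})$ be the closure of the union of the spans of $s$ of its points. It is *defective* if its dimension is less than
$$\min\{h^0(dL)-1,\ s(\dim O_{k,X,d}+1)-1\}.$$

**Corollary 4.1.** *Keep the hypotheses of Theorem 0.3, and let $a$ be an integer such that $aL-K_X$ is ample.*

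*(i) If $m>wd$, no member of $|dL|$ contains $s$ general points of multiplicity $m$. If $m\le w(d-a)-n+1$, these points impose independent conditions on $|dL|$.*

*(ii) The variety $\sigma_s(O_{k,X,d})$ can be defective only if*
$$w(d-a)-n-1<k\le wd-1 .$$

*Proof:* (i) The first assertion is Theorem 3.1. For the second, write
$$dL-mE=K_{\widetilde X}+\big((d-a)L-(m+n-1)E\big)+(aL-K_X).$$
The second summand is nef by Theorem 3.2, and the third is nef and big. So $H^1(\widetilde X,dL-mE)=0$ by the Kawamata–Viehweg theorem, and the conditions are independent. Independence is an open condition, so it holds for general points.

(ii) Take a general point of $O_{k,X,d}$, lying in the $k$-th osculating space to $X$ at $P$. Differentiating a local parametrization shows that the tangent space at this point lies between the $k$-th and the $(k+1)$-th osculating spaces at $P$ (compare [BCGI2], Lemma 1.2). We apply Terracini's Lemma.

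If $k+1>wd$, then by (i) the $k$-th osculating spaces at $s$ general points span the ambient space. So the secant variety fills it.

If $k+2\le w(d-a)-n+1$, then by (i) the $(k+1)$-th osculating spaces at $s$ general points are independent. Hence so are the tangent spaces, and the secant variety has dimension $s(\dim O_{k,X,d}+1)-1$. ∎

**Corollary 4.2.** *Let $n\ge3$ and $s\ge2^n+n+1$.*

*(i) A nonzero form of degree $d$ with multiplicity at least $m$ at $s$ very general points of $\mathbb P^n$ satisfies $d\ge s^{1/n}m$.*

*(ii) If $d+n+1>s^{1/n}(m+n-1)$, then $s$ general points of multiplicity $m$ impose independent conditions in degree $d$.*

*(iii) The variety $\sigma_s(O_{k,n,d})$ can be defective only if*
$$\left(\frac{d+n+1}{k+n+1}\right)^n\le s\le\left(\frac d{k+1}\right)^n .$$

*Proof:* The pair $(\mathbb P^n,\mathcal O(2))$ is admissible, with $v=2^n$ and $w=2s^{-1/n}$. By Appendix A.2, Theorem 0.3 applies. Part (i) follows by applying it to the square of the form.

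Let $\mathsf h$ be the hyperplane class. Then $\mathsf h-s^{-1/n}E$ is nef, so $\mathsf h-uE$ is ample for $0<u<s^{-1/n}$. Since
$$d\mathsf h-mE=K_{\widetilde X}+(d+n+1)\mathsf h-(m+n-1)E,$$
part (ii) follows from Kodaira vanishing. Part (iii) follows as in Corollary 4.1. ∎

## APPENDIX: Calculations

**A.1** We prove that, if $h^0(K_S+L)>0$, then every net in $\mathbb P(\mathcal V)$ contains a curve with a singular point which is not a node.

Write $K=K_S$ and $c_2=c_2(S)$. Let $\mathbb F$ be the threefold of tangent directions of $S$, with tautological subbundle $\mathcal U\subset T_S$, and put $\kappa=c_1(\mathcal U^*)$. Then $\kappa$ has degree $1$ on the fibres over $S$, and $\kappa^2=K\kappa-c_2$.

Let $\mathcal G$ be the quotient of the bundle of $2$-jets of $L$ by the line subbundle $L\otimes(\mathcal U^\perp)^{\otimes2}$. It has rank $5$. A section of $L$ maps to zero in $\mathcal G$ at some point over $P$ exactly when it is singular at $P$ with degenerate quadratic part.

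The bundle $\mathcal G$ is an extension of the bundle $J^1L$ of $1$-jets by $L\otimes\Omega_S\otimes\mathcal U^*$. Their total Chern classes are
$$c(J^1L)=1+(3L+K)+(3L^2+2KL+c_2),$$
$$c(L\otimes\Omega_S\otimes\mathcal U^*)=1+(2L+K+2\kappa)+\big(L^2+KL+2(L+K)\kappa\big).$$
Hence
$$c_3(\mathcal G)=2(3L+K)(L+K)+2(3L^2+2KL+c_2)=12L(L+K)+2(K^2+c_2).$$
This is the classical number of cuspidal curves in a net. By Noether's formula, Riemann–Roch and Kodaira vanishing, it equals $24\,h^0(K+L)>0$.

A net with no curve of the required kind would give a trivial subbundle of rank $3$ of $\mathcal G$. Then $c_3(\mathcal G)=0$, a contradiction. ∎

**A.2** If $v\ge n$, then
$$v\Big(1+\frac1v\Big)^n\le v\exp\Big(\frac nv\Big)<v+2n,$$
because $\exp(t)<1+2t$ for $0<t\le1$. If $v=2^n$, then
$$v\Big(1+\frac1v\Big)^n\le v+n+\frac1v\sum_{i\ge2}\binom ni<2^n+n+1 .\qquad∎$$
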